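\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathrm P}
\newcommand{\RR}{\mathbb R}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Compression of injective spaces and CAT(0) spaces]
{Compression of uniform embeddings of injective spaces and CAT(0) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Which nonpositively curved groups embed in Hilbert space as well as a tree
does? We show that all groups acting properly and coboundedly on injective
metric spaces do, and in the non-amenable case we find all attainable
compression bounds. In particular, every Helly group has Hilbert space
compression 1. We also prove that every CAT(0) group and every systolic group
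has property A and Hilbert space compression at least $1/2$.
\end{abstract}

\maketitle

\section{Introduction}

Uniform embeddings into Hilbert space go back to Gromov~\cite{Gr}. Much of
their importance comes from Yu's theorem~\cite{Yu} that, for a finitely
generated group, such an embedding yields the coarse Baum--Connes conjecture.

\begin{defn}
The {\it compression} of a map $f$ from a metric space $X$ to a Hilbert space
$\HH$ is
$$\rho_f(t)=\inf\{\|f(x)-f(y)\| : d(x,y)\ge t\}.$$
We call $f$ a {\it uniform embedding} if $\rho_f(t)\to\infty$ and
$\|f(x)-f(y)\|$ is bounded above by a non-decreasing function of $d(x,y)$.
\end{defn}

The notation $g\preceq h$ means that $g(t)\le Ch(t)$ for some $C$ and all
large $t$. The {\it Hilbert space compression} $R(G)$ of a finitely generated
group~\cite{GK} is the supremum of the exponents $\theta$ such that
$\rho_f\succeq t^\theta$ for some uniform embedding $f$ of $G$. Throughout,
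$\rho\colon\RR_+\to\RR_+$ denotes a non-decreasing unbounded function.

Building on~\cite{GK,CN}, Brodskiy and Sonkin~\cite{BS} embedded hyperbolic
groups and locally finite, finite dimensional CAT(0) cube complexes with
compression $\succeq t/(\sqrt{\ln t}\,\ln\ln t)$. Tessera~\cite{Te} then
found the exact answer for the free group and for non-elementary hyperbolic
groups: an embedding with $\rho_f\succeq\rho$ exists if and only if
\begin{equation}\label{C}
\int_1^\infty\Big(\frac{\rho(t)}{t}\Big)^2\,\frac{dt}{t}<\infty .
\end{equation}
Condition~\eqref{C} is also sufficient for connected Lie groups~\cite{Te}. It
is sufficient for spaces of finite Assouad--Nagata dimension too, since these
have padded random partitions~\cite{NS}. This covers mapping class
groups~\cite{Hu} and certain systolic complexes~\cite{BCGO2}.

For wider classes of nonpositively curved groups, even the existence of a
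uniform embedding has been open. \v Spakula and Wright~\cite{SW} proved Yu's
property A, which implies embeddability, for coarse median groups of finite
rank. Blufstein, Chepoi, Gui and Osajda~\cite{BCGO1} adapted their method to
systolic complexes with small intervals. They record embeddability as unknown
for CAT(0) groups, for systolic groups and for $C(4)$--$T(4)$ small
cancellation groups.

Section~\ref{partitions} collects known facts about random partitions. In
Section~\ref{injective} we prove our main result, Theorem~\ref{main}: {\it
condition~\eqref{C} is sufficient for every injective metric space that has
finite dimension or bounded geometry.} It therefore holds for every group
acting properly and coboundedly on an injective space, and for non-amenable
groups it cannot be weakened. Both embedding theorems of~\cite{BS} follow,
with the bound~\eqref{C} and without local finiteness. The theorem also
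applies to all Helly groups, among them Garside groups, Artin groups of type
FC and finitely presented graphical $C(4)$--$T(4)$ groups, and to all
hierarchically hyperbolic groups.

Section~\ref{CAT} treats arbitrary CAT(0) spaces of bounded geometry and
uniformly locally finite systolic complexes. We prove that they have property
A and admit uniform embeddings with
$$\rho_f(t)\succeq\frac{\sqrt t}{\sqrt{\ln t}\,\ln\ln t}.$$
Hence all CAT(0) groups and all systolic groups are exact. This answers
Question~10.1 of~\cite{BCGO1}. Bounded geometry cannot be dropped, because a
CAT(0) space can contain expanders~\cite{Ko}. We do not claim that the
exponent $1/2$ is sharp, and we leave open whether $R(G)=1$ for every CAT(0)
group.

From~\cite{SW} we borrow the idea of following a whole ball around a point
$x$ instead of $x$ alone. There, however, the ball is pushed toward a base
point, and one has to bound the size of its image. In both of our proofs the
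base point travels toward the ball, and no bound on intervals is needed.

\section{Uniform embeddings from random partitions}\label{partitions}

All balls are closed, and $B_S(x,r)=S\cap B(x,r)$. A space $X$ has {\it
bounded geometry} if there are a subset $N$, called a {\it net}, a number
$r_0>0$ and a function $\beta$ such that every point lies within $r_0$ of $N$
and every ball of radius $r$ contains at most $\beta(r)$ points of $N$. A
space on which a finitely generated group acts properly and coboundedly has
bounded geometry: take an orbit for $N$. Actions are always isometric, and
proper means metrically proper.

The following upper bound combines Tessera's refinement~\cite{Te} of
Bourgain's theorem on binary trees with the fact that a non-amenable group
contains a quasi-isometrically embedded $3$-regular tree~\cite{BeS}.

\begin{thm}[\cite{Te}]\label{upper}
The compression of any uniform embedding of a non-amenable finitely generated
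group into Hilbert space satisfies~\eqref{C}.
\end{thm}

We build embeddings one scale at a time, as in~\cite{Te}.

\begin{lem}\label{scales}
Let $0<\theta\le1$ and $C>0$. Suppose that for every large $R$ there is a
$1$-Lipschitz map $\Phi_R\colon X\to\HH$ such that
$\|\Phi_R(x)-\Phi_R(y)\|\ge R^\theta/C$ whenever $d(x,y)>R$. If
$\int_1^\infty\rho(t)^2t^{-2\theta-1}\,dt<\infty$, then $X$ has a Lipschitz
embedding $f$ into a Hilbert space with $\rho_f\succeq\rho$.
\end{lem}

\begin{proof}
Fix $o\in X$ and a large $i_0$, and put
$$f(x)=\bigoplus_{i\ge i_0}\rho(2^{i+1})\,2^{-i\theta}
\big(\Phi_{2^i}(x)-\Phi_{2^i}(o)\big).$$
The coefficients are square summable, by comparison with the integral. So $f$
is well defined and Lipschitz. If $2^i<d(x,y)\le2^{i+1}$ with $i\ge i_0$, the
$i$-th summand gives $\|f(x)-f(y)\|\ge\rho(d(x,y))/C$.
\end{proof}

A partition {\it cuts} a set if the set is not contained in a single part.

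\begin{defn}
A metric space $X$ satisfies $\PP(k,D,p)$ if every finite $S\subset X$ has a
random partition into parts of diameter at most $D$ such that, for each
$x\in S$, the ball $B_S(x,k)$ is uncut with probability at least $p$.
\end{defn}

The next two lemmas are versions of standard arguments of Rao~\cite{Ra} and
Bartal~\cite{Ba}, respectively.

\begin{lem}\label{rao}
If $X$ satisfies $\PP(k,D,\frac12)$, then there is a $1$-Lipschitz map $\Phi$
from $X$ to a Hilbert space with $\|\Phi(x)-\Phi(y)\|\ge k/2$ whenever
$d(x,y)>D$.
\end{lem}

\begin{proof}
Let $S\subset X$ be finite, and let $U_x$ be the random part containing $x$.
Take orthonormal vectors $e_U$ indexed by the subsets of $S$, and view
$$\Phi_S(x)=\tfrac12\min\{k,\dist(x,S\setminus U_x)\}\,e_{U_x}$$
as an element of the Hilbert space of random vectors. This map is
$1$-Lipschitz, and $k^2/8\le\|\Phi_S(x)\|^2\le k^2/4$. If $d(x,y)>D$, then
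$\Phi_S(x)$ and $\Phi_S(y)$ are orthogonal, so they are at least $k/2$ apart.
An ultralimit over the finite subsets of $X$ gives $\Phi$.
\end{proof}

\begin{lem}\label{cover}
Let $S$ be a finite metric space, $k>0$, and $J\ge1$ an integer. Let $\nu$ be
a finite measure on the set of subsets of $S$ such that for every $x\in S$
$$\nu\{U: x\in U\}\le m,\qquad \nu\{U: B_S(x,(J+1)k)\subset U\}\ge1 .$$
Then $S$ has a random partition, each part of which lies in a set of positive
$\nu$-measure, that cuts any given ball $B_S(x,k)$ with probability at most
$4\ln(2mJ)/J$.
\end{lem}

\begin{proof}
Put $q=(2mJ)^{1/J}$. Draw an infinite sequence of independent pairs $(U,j)$,
where $1\le j\le J$, with probabilities proportional to $q^j\nu(U)$. The {\it
core} of a pair is $\{y\in S:B_S(y,jk)\subset U\}$. Almost surely the cores
cover $S$. Assign each point to the first core that contains it.

Fix $x$ and put $a_j=\nu\{U:B_S(x,jk)\subset U\}$. The ball $B_S(x,k)$ is
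uncut if the first core that meets it contains it. The core of $(U,j)$
contains this ball if $B_S(x,(j+1)k)\subset U$. It can meet the ball only if
$B_S(x,(j-1)k)\subset U$. Write $\Sigma=\sum_{j=1}^Jq^ja_{j+1}$, so that
$\Sigma\ge q^J=2mJ$. Then the ball is uncut with probability at least
$$\frac{\Sigma}{\sum_{j=1}^Jq^ja_{j-1}}\ge\frac{\Sigma}{q^2(2m+\Sigma)}
\ge\frac{q^{-2}}{1+1/J}\ge1-\frac{2\ln(2mJ)+1}{J}.$$
It remains to note that $1\le2\ln(2mJ)$.
\end{proof}

\section{Uniform embeddings of injective spaces}\label{injective}

A metric space $E$ is {\it injective} if any family of balls $B(p_i,r_i)$
with $d(p_i,p_j)\le r_i+r_j$ for all $i,j$ has a common point. A finite
subset $S$ of an injective space $E$ lies in an injective subspace of $E$
that embeds isometrically in $\ell_\infty(S)$, namely its injective hull
(see~\cite{La}).

A subset of $E$ is {\it admissible} if it is a non-empty intersection of a
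non-empty family of balls. We write $d_H$ for the Hausdorff distance. An {\it
$n$-cube of side $a$} is an isometric copy of $[0,a]^n\subset\ell_\infty^n$.

The following facts are classical; for (2), compare~\cite{Si}.

\begin{lem}\label{select}
Let $E$ be injective.
\begin{itemize}
\item[(1)] If $A=\bigcap_iB(p_i,r_i)$ is non-empty, $e\ge0$ and
$d(w,p_i)\le r_i+e$ for all $i$, then $\dist(w,A)\le e$.
\item[(2)] One can choose a point $c(A)\in A$ in every admissible set $A$ so
that $d(c(A),c(A'))\le d_H(A,A')$.
\end{itemize}
\end{lem}

\begin{proof}
(1) Add $B(w,e)$ to the family of balls.

(2) Well-order the admissible sets, and suppose that $c(A')$ has been chosen
for all $A'$ preceding $A$. The balls defining $A$ and the balls
$B(c(A'),d_H(A,A'))$ satisfy the pairwise inequalities. Let $c(A)$ be a
common point.
\end{proof}

The next lemma is the heart of the proof. It gives a short list of ways to
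walk from $z$ toward a point $x$. For at least one of them, the endpoint
hardly changes as $x$ ranges over a large ball.

\begin{lem}\label{walk}
Let $E$ be an injective space with no $n$-cube of side $5b$, where $n\ge1$
and $b>0$. Let $z\in E$, $R\ge10^{n+2}b$ and $s=R/(100n)$. There is a family
of at most $(R/b)^n$ maps $g_\alpha\colon\{x:d(z,x)\ge R/3\}\to E$ such that
\begin{itemize}
\item[(1)] $d(g_\alpha(x),x)\le d(z,x)-R/20$ for all $\alpha$ and $x$;
\item[(2)] if $d(z,x)\ge R/2$, then $g_\alpha(B(x,s))$ has diameter at most
$4\cdot10^nb$ for some $\alpha$.
\end{itemize}
\end{lem}

\begin{proof}
{\it The maps.} For $v\in E$ and $Y=B(x,a)$ with $d(v,x)\ge2a+b$, put
$$W(v,Y)=B(v,b)\cap\bigcap_{y\in Y}B\big(y,\,d(v,y)-b\big).$$
Each ball $B(y,d(v,y)-b)$ contains $x$, and its radius and $b$ add up to
$d(v,y)$. Hence $W(v,Y)$ is non-empty. By the triangle inequality,
\begin{equation}\label{exact}
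d(w,y)=d(v,y)-b\qquad\text{for all } w\in W(v,Y),\ y\in Y.
\end{equation}
A {\it step from $v$ toward $Y$} is the move from $v$ to $c(W(v,Y))$.

Let $T=\lfloor R/(10b)\rfloor$. Below we take at most $T$ steps from $z$,
toward balls of radius at most $2ns=R/50$ whose common centre is at distance
at least $R/3$ from $z$. All these steps are defined, because
$R/3-Tb\ge R/25+b$.

Let $\alpha=(j_0,\dots,j_{T-1})$ be a non-decreasing sequence in
$\{1,\dots,n\}$. There are at most $(T+1)^n\le(R/b)^n$ such sequences. Define
$g_\alpha(x)$ as the point reached from $z$ by $T$ steps, the step at time
$t$ being taken toward $B(x,(2j_t-1)s)$. By~\eqref{exact},
$d(g_\alpha(x),x)=d(z,x)-Tb$. This proves (1).

\smallskip
{\it The choice of $\alpha$.} Fix $x$ with $d(z,x)\ge R/2$. Put
$Y_j=B(x,2js)$ and $\tau_j=10^jb$ for $0\le j\le n$. For $j\ge1$, call a
point $v$ {\it $j$-critical} if some $w\in B(v,2\tau_j)$ satisfies
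$$\sup_{y\in Y_j}\big(d(w,y)-d(v,y)\big)>
\sup_{y\in Y_{j-1}}\big(d(w,y)-d(v,y)\big)+\tau_j .$$
We construct a reference path $z_0=z,z_1,z_2,\dots$ in phases. Put $t_0=0$.
Phase $j$ starts at time $t_{j-1}$ and consists of steps toward $Y_j$. It
ends at the first time $t_j>t_{j-1}$ at which either $z_{t_j}$ is
$j$-critical or $t_j=T$. The construction stops at time $T$.

We claim that time $T$ is reached within $n$ phases. Suppose not. Then
$z_{t_j}$ is $j$-critical for $j=1,\dots,n$. Choose witnesses
$w_j\in B(z_{t_j},2\tau_j)$ and $y_j\in Y_j$, so that the functions
$u_j(y)=d(w_j,y)-d(z_{t_j},y)$ satisfy
\begin{equation}\label{u}
|u_j|\le2\tau_j,\qquad u_j(y_j)>u_j(y_i)+\tau_j\quad\text{for } i<j .
\end{equation}
Put $z^*=z_{t_n}$ and $l_j=(t_n-t_j)b$. Then $d(z_{t_j},z^*)\le l_j$. Every
step after time $t_j$ is taken toward a ball containing $y_j$,
so~\eqref{exact} gives $d(z_{t_j},y_j)=d(z^*,y_j)+l_j$. Therefore
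\begin{equation}\label{transport}
d(w_j,y_i)\le d(z^*,y_i)+l_j+u_j(y_i),\qquad\text{with equality if } i=j.
\end{equation}
For $\sigma$ in the box $Q=\prod_{j=1}^n[\tau_j/2,\tau_j]$ define
$$r_j=d(z^*,y_j)-5\tau_n+\sigma_j,\qquad
r'_j=l_j+u_j(y_j)+5\tau_n-\sigma_j,$$
$$A(\sigma)=\bigcap_{j=1}^n\big(B(y_j,r_j)\cap B(w_j,r'_j)\big).$$
We check the pairwise inequalities for these balls. Since
$d(z^*,x)\ge2R/5$, $d(x,y_j)\le R/50$ and $\tau_n\le R/100$, all the balls
$B(y_j,r_j)$ contain $x$. Since $r'_j\ge l_j+2\tau_j$, all the balls
$B(w_j,r'_j)$ contain $z^*$. For the mixed pairs,~\eqref{transport} gives
$$r_i+r'_j-d(y_i,w_j)\ge u_j(y_j)-u_j(y_i)+\sigma_i-\sigma_j,$$
and both sides vanish if $i=j$. By~\eqref{u}, the right side is at least
$\tau_j-\sigma_j\ge0$ if $i<j$. If $i>j$, it is at least
$-4\tau_j+5\tau_j-\tau_j=0$.

Thus $A(\sigma)$ is non-empty. As $r_j+r'_j=d(y_j,w_j)$, each of its points
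is at distance exactly $r_j$ from $y_j$. Hence the map
$\sigma\mapsto c(A(\sigma))$ does not decrease $\ell_\infty$-distances. By
Lemma~\ref{select} it does not increase them either. So $Q$ embeds
isometrically in $E$. But $Q$ contains an $n$-cube of side $\tau_1/2=5b$,
a contradiction. This proves the claim.

Now define $\alpha$ by $j_t=j$ for $t_{j-1}\le t<t_j$.

\smallskip
{\it Stability.} Let $x'\in B(x,s)$, and let $z'_0=z,\dots,z'_T$ be the path
defining $g_\alpha(x')$. We show by induction on $j$ that
\begin{equation}\label{close}
d(z_{t_j},z'_{t_j})\le2\tau_j .
\end{equation}
This is trivial for $j=0$. At the start of phase $j$ the two paths are then
at most $e=2\tau_{j-1}=\tau_j/5$ apart. During this phase the second path
steps toward $Y'=B(x',(2j-1)s)$, and $Y_{j-1}\subset Y'\subset Y_j$. So
by~\eqref{exact},
\begin{equation}\label{profile}
|d(z_t,y)-d(z'_t,y)|\le e\qquad\text{for } y\in Y',\ t_{j-1}\le t\le t_j .
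\end{equation}
Let us show that $d(z_t,z'_t)\le e+\tau_j$ for $t_{j-1}\le t<t_j$. Assume
this for some $t$ with $t+1<t_j$, and put $A=W(z_t,Y_j)$ and $A'=W(z'_t,Y')$.

If $w\in A$, then $d(w,z'_t)\le b+e+\tau_j$. Also
$d(w,y)\le d(z'_t,y)-b+e$ for $y\in Y'$, by~\eqref{profile}.
Lemma~\ref{select}(1) gives $\dist(w,A')\le e+\tau_j$.

If $w\in A'$, then $d(w,z_t)\le b+e+\tau_j$, and therefore
$d(w,z_{t+1})\le2b+e+\tau_j\le2\tau_j$. By~\eqref{exact}
and~\eqref{profile}, we have $d(w,y)-d(z_{t+1},y)\le e$ on $Y_{j-1}$. The
point $z_{t+1}$ is not $j$-critical, so
$$d(w,y)\le d(z_{t+1},y)+e+\tau_j=d(z_t,y)-b+e+\tau_j
\qquad\text{for all } y\in Y_j.$$
Lemma~\ref{select}(1) gives $\dist(w,A)\le e+\tau_j$.

Consequently $d(z_{t+1},z'_{t+1})\le d_H(A,A')\le e+\tau_j$, as required. The
last step of the phase adds at most $2b$ to the distance, and
$e+\tau_j+2b\le2\tau_j$. This proves~\eqref{close}. Hence
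$g_\alpha(B(x,s))\subset B(z_T,2\tau_n)$, which gives (2).
\end{proof}

The lemma lets us turn partitions at one scale into relatively better
partitions at a larger scale.

\begin{lem}\label{boot}
For every $n\ge1$ and $0<p\le1$ there is a constant $M=M(n,p)$ with the
following property. If an injective space $E$ has no $n$-cube of side
$10^{-n-4}k$ and satisfies $\PP(k/1000,D,p)$, then it satisfies
$\PP(k,\max\{Mk,200D\},\frac12)$.
\end{lem}

\begin{proof}
Put $b=10^{-n-4}k$ and $R_0=\max\{Mk/2,100D\}$, where $M\ge800n$ will be
fixed below. Let $R\ge R_0$, and let $S$ be a finite subset of a ball
$B(z,R)$. We first partition $S$ at random into sets lying in balls of radius
$0.96R$.

Take $s$ and the maps $g_\alpha$ from Lemma~\ref{walk}, and let
$S'=\{x\in S:d(z,x)\ge R/3\}$. For each $\alpha$, partition $g_\alpha(S')$ at
random using $\PP(k/1000,D,p)$, and pull this partition back to $S'$. Let
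$\nu_\alpha(U)$ be the probability that $U$ is one of the resulting parts.
Put $U_0=B_S(z,0.96R)$ and
$$\nu=\delta_{U_0}+\frac1p\sum_\alpha\nu_\alpha .$$
By Lemma~\ref{walk}(1), each set of positive $\nu_\alpha$-measure lies in a
ball of radius $0.95R+D\le0.96R$. The sets containing a given point have
total $\nu$-measure at most $m=2(R/b)^n/p$.

The sets containing a given ball $B_S(x,s)$ have total $\nu$-measure at least
$1$. Indeed, if $d(z,x)<R/2$, then $U_0$ is such a set. Otherwise, by
Lemma~\ref{walk}(2), some $g_\alpha$ maps $B_S(x,s)$ into the ball of radius
$k/1000$ about $g_\alpha(x)$, and that ball is uncut with probability at
least $p$.

Apply Lemma~\ref{cover} with $J=\lfloor s/k\rfloor-1\ge R/(200nk)$. We obtain
a random partition of $S$ whose parts lie in balls of radius $0.96R$. It cuts
a given ball $B_S(x,k)$ with probability at most
$$C\,\frac{\ln(R/k)}{R/k},$$
where $C$ depends only on $n$ and $p$.

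Now let $S\subset E$ be any finite set, and put $R_i=R_0/0.96^i$. Choose $I$
so that $S$ lies in a ball of radius $R_I$. Partition $S$ as above with
$R=R_I$, then each part with $R=R_{I-1}$, and so on down to $R=R_1$. The
final parts have diameter at most $2R_0$. A given ball $B_S(x,k)$ is cut with
probability at most
$$C\sum_{i\ge1}\frac{\ln(R_i/k)}{R_i/k}.$$
Since $R_0/k\ge M/2$, this is at most $\frac12$ if $M$ is large enough in
terms of $C$.
\end{proof}

\begin{thm}\label{main}
Let $E$ be an injective metric space that has finite topological dimension or
bounded geometry. Then for every $\rho$ satisfying~\eqref{C} there is a
uniform embedding $f$ of $E$ into Hilbert space with $\rho_f\succeq\rho$.
\end{thm}

\begin{proof}
By Lemmas~\ref{rao} and~\ref{scales} (with $\theta=1$), it suffices to find
$K$ such that $E$ satisfies $\PP(k,Kk,\frac12)$ for all large $k$.

Suppose first that $\dim E<n$, so that $E$ has no $n$-cube of any positive
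side. Put $M=M(n,\frac12)$. Let $S\subset E$ be finite, and let $E'\subset E$
be its injective hull. A randomly translated grid of side $4|S|k$ in
$\ell_\infty(S)$ cuts a given ball of radius $k$ with probability at most
$\frac12$. So $E'$ satisfies $\PP(k,Kk,\frac12)$ for all $k>0$, with
$K=4|S|$. Lemma~\ref{boot}, applied to $E'$, allows us to replace $K$ by
$\max\{M,K/5\}$. After finitely many repetitions we reach $K=M$. This
constant does not depend on $S$, so $E$ satisfies $\PP(k,Mk,\frac12)$ for all
$k>0$.

Suppose now that $E$ has bounded geometry, with net $N$ and data $r_0,\beta$.
The vertices of an $n$-cube of side $3r_0$ lie within $r_0$ of $2^n$ distinct
net points, and these lie in one ball of radius $4r_0$. Fix $n$ with
$2^n>\beta(4r_0)$, so that there is no such cube. Put
$k_0=3\cdot10^{n+4}r_0$. Then Lemma~\ref{boot} is available for all
$k\ge k_0$.

Given a finite $S\subset E$, order the net points within $r_0+2k_0$ of $S$
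uniformly at random. Assign each point of $S$ to the first net point within
$r_0+k_0$ of it. The ball $B_S(x,k_0)$ is uncut if the first net point in
$B(x,r_0+2k_0)$ lies in $B(x,r_0)$. Hence $E$ satisfies
$\PP(k_0,2r_0+2k_0,p)$ with $p=1/\beta(r_0+2k_0)$.

Write $k_i=1000^ik_0$. One application of Lemma~\ref{boot} gives
$\PP(k_1,Kk_1,\frac12)$ for some $K\ge M(n,\frac12)$. By induction the same
lemma gives $\PP(k_i,Kk_i,\frac12)$ for all $i\ge1$. Therefore
$\PP(k,1000Kk,\frac12)$ holds for all $k\ge k_0$.
\end{proof}

A finite dimensional CAT(0) cube complex becomes injective when its cubes are
given the $\ell_\infty$-metric~\cite{Bo}, and this change of metric is
bi-Lipschitz. So Theorem~\ref{main} applies to every such complex, locally
finite or not.

\begin{thm}\label{groups}
Let a finitely generated group $G$ act properly and coboundedly on an
injective metric space. For every $\rho$ satisfying~\eqref{C}, there is a
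uniform embedding $f$ of $G$ into Hilbert space with $\rho_f\succeq\rho$. In
particular, $R(G)=1$. If $G$ is non-amenable, then such an embedding exists
only when $\rho$ satisfies~\eqref{C}.
\end{thm}

\begin{proof}
An injective space is geodesic, so the orbit map is a quasi-isometry. The
space has bounded geometry, and Theorem~\ref{main} gives the embedding. The
last statement follows from Theorem~\ref{upper}.
\end{proof}

Such actions exist for hyperbolic groups~\cite{La}, for hierarchically
hyperbolic groups~\cite{HHP} and for Helly groups~\cite{CCGHO}. The last
class contains the cocompactly cubulated groups and the finitely presented
graphical $C(4)$--$T(4)$ groups~\cite{CCGHO}, as well as the Garside groups
of finite type and the Artin groups of type FC~\cite{HO}.

\section{Uniform embeddings of CAT(0) spaces}\label{CAT}

In a CAT(0) space one usually cannot approach all points of a ball at unit
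speed, so~\eqref{exact} is not available. We can still approach them all at a
definite speed.

Let $X$ be a geodesic space of bounded geometry, with net $N$. Suppose that
for all $z,x\in N$ a constant speed geodesic $\sigma_{zx}\colon[0,1]\to X$
from $z$ to $x$ has been chosen, and that for some $\lambda\ge1$ and
$\kappa\ge0$
\begin{equation}\label{convex}
d(\sigma_{zx}(u),\sigma_{zy}(u))\le\lambda u\,d(x,y)+\kappa
\qquad(x,y,z\in N,\ 0\le u\le1).
\end{equation}
In a CAT(0) space this holds with $\lambda=1$ and $\kappa=0$. In the
$1$-skeleton of a uniformly locally finite systolic complex, with $N$ the set
of vertices, it holds for the good geodesics of Osajda and
Przytycki~\cite[Section~3]{OP}; see also~\cite{FO}.

\begin{lem}\label{descent}
Put $\varepsilon=1/(4\lambda)$, $l=2(\kappa+r_0+1)$ and $L=l+r_0$. If
$z,x\in N$ and $d(z,x)\ge l$, then some $z'\in B_N(z,L)$ satisfies
$$d(z',y)\le d(z,y)-1\qquad\text{for all } y\in B_N(x,\varepsilon d(z,x)).$$
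\end{lem}

\begin{proof}
Let $u=l/d(z,x)$, and choose $z'\in N$ within $r_0$ of $\sigma_{zx}(u)$. For
$y$ as in the statement we have $\lambda u\,d(x,y)\le l/4$ and
$u\,d(z,y)\ge3l/4$. Passing through $\sigma_{zx}(u)$ and $\sigma_{zy}(u)$, we
get
$$d(z',y)\le r_0+\Big(\frac l4+\kappa\Big)+\Big(d(z,y)-\frac{3l}4\Big)
=d(z,y)-1.\qedhere$$
\end{proof}

Recall that $N$ has {\it property A} if and only if, for all $r,\delta>0$,
there are unit vectors $\xi_x\in\ell_2(N)$, each supported within a uniformly
bounded distance of $x$, such that $\|\xi_x-\xi_y\|\le\delta$ whenever
$d(x,y)\le r$ (see~\cite{Tu}). We say that $X$ has property A if $N$ does.

We will obtain $\xi_x$ from a random walk that descends toward $x$. At
distance $r$ from $x$, the steps of the walks aimed at $x$ and at a nearby
point differ by $O(1/r)$. The sum of these errors diverges. However, in the
Hellinger distance it is their squares that add up, as in Kakutani's theorem
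on product measures~\cite{Ka}.

\begin{thm}\label{catthm}
Let $X$ be a geodesic space of bounded geometry satisfying~\eqref{convex}.
Then $X$ has property A. Moreover, if
\begin{equation}\label{half}
\int_1^\infty\frac{\rho(t)^2}{t^2}\,dt<\infty,
\end{equation}
then there is a uniform embedding $f$ of $X$ into Hilbert space with
$\rho_f\succeq\rho$.
\end{thm}

\begin{proof}
All points in this proof belong to $N$. Fix $R\ge l$. The {\it options} at a
point $z$ are the points $z'\in B_N(z,L)$ and a symbol $*$, meaning ``stop''.
Given a target $x$, assign to them the weights
\begin{align*}
w_x(z,z')&=\dist\big(x,\{y\in N: d(z',y)>d(z,y)-1\}\big),\\
w_x(z,*)&=\max\{0,\,2R-d(z,x)\}.
\end{align*}
The set in the first line contains $z$, so the weights are finite. Each
weight is a $1$-Lipschitz function of $x$.

Regard $w_x(z)$ as a Euclidean vector with at most $\beta(L)+1$ coordinates.
If $d(z,x)\le R$, then $w_x(z,*)\ge R$. Otherwise Lemma~\ref{descent} gives
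an option of weight at least $\varepsilon d(z,x)$. In both cases
$\|w_x(z)\|\ge\varepsilon\max\{R,d(z,x)\}$. Therefore the unit vectors
$a_x(z)=w_x(z)/\|w_x(z)\|$ satisfy
\begin{equation}\label{step}
\|a_x(z)-a_y(z)\|\le\frac{2\|w_x(z)-w_y(z)\|}{\|w_x(z)\|}
\le\frac{C_0\,d(x,y)}{\max\{R,d(z,x)\}},
\end{equation}
where $C_0=2\sqrt{\beta(L)+1}/\varepsilon$.

Consider the Markov chain that, at $z$, takes the option $v$ with probability
$a_x(z,v)^2$. If $a_x(z,z')>0$, then $d(z',x)\le d(z,x)-1$. So the chain
stops after finitely many moves, and it can stop only inside $B(x,2R)$. Let
$\mu_x^z$ be the distribution of the stopping point when the chain starts at
$z$. Then
$$\mu_x^z=a_x(z,*)^2\,\delta_z+\sum_{z'}a_x(z,z')^2\,\mu_x^{z'}.$$

Fix $x$ and $y$, and put
$$h(z)=\tfrac12\Big\|\sqrt{\mu_x^z}-\sqrt{\mu_y^z}\Big\|^2
=1-\Big\langle\sqrt{\mu_x^z},\sqrt{\mu_y^z}\Big\rangle .$$
Applying the Cauchy--Schwarz inequality at each point of $N$ and summing, we
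get
$$1-h(z)\ge a_x(z,*)a_y(z,*)+\sum_{z'}a_x(z,z')a_y(z,z')\big(1-h(z')\big).$$
Now $\langle a_x(z),a_y(z)\rangle=1-\frac12\|a_x(z)-a_y(z)\|^2\le1$. It
follows that
\begin{equation}\label{rec}
h(z)\le\tfrac12\|a_x(z)-a_y(z)\|^2+\max\{h(z'):a_x(z,z')>0\},
\end{equation}
where the maximum of the empty set is $0$.

Fix a base point $o$. Iterate~\eqref{rec} from $o$, always passing to a point
at which the maximum is attained. The distance to $x$ drops by at least $1$
each time, so the integer parts of these distances are distinct.
By~\eqref{step},
$$h(o)\le\frac{C_0^2\,d(x,y)^2}{2}\sum_{i=0}^\infty\frac1{\max\{R,i\}^2}
\le\frac{2C_0^2\,d(x,y)^2}{R}.$$
Thus the unit vectors $\xi_x=\sqrt{\mu_x^o}$ are supported in $B(x,2R)$ and
satisfy
$$\|\xi_x-\xi_y\|\le\frac{2C_0\,d(x,y)}{\sqrt R}.$$
Since $R$ can be arbitrarily large, this proves property A.

The map $x\mapsto\sqrt R\,\xi_x/(2C_0)$ is $1$-Lipschitz. If $d(x,y)>4R$,
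then $\xi_x$ and $\xi_y$ are orthogonal, so the images of $x$ and $y$ are
$\sqrt{2R}/(2C_0)$ apart. Lemma~\ref{scales} with $\theta=\frac12$ gives the
required embedding of $N$. To embed $X$, precompose it with a map $X\to N$
that moves points by at most $r_0$.
\end{proof}

\begin{thm}
Let $G$ act properly and cocompactly on a proper CAT(0) space or on a
systolic complex. Then $G$ has property A and is exact. For every $\rho$
satisfying~\eqref{half}, it has a uniform embedding $f$ into Hilbert space
with $\rho_f\succeq\rho$. In particular, $R(G)\ge\frac12$.
\end{thm}

\begin{proof}
The CAT(0) space, or the $1$-skeleton of the complex, is quasi-isometric to
$G$. It has bounded geometry and satisfies~\eqref{convex}, so
Theorem~\ref{catthm} applies. Property A and the compression bounds pass to
$G$ under the quasi-isometry. For finitely generated groups, property A is
equivalent to exactness~\cite{Oz}.
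\end{proof}

\end{document}
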